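\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{Claim}[section]

\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\R}{\mathbb{R}}
\newcommand{\II}{\mathcal{I}}

\numberwithin{equation}{section}

\begin{document}

\title{Edges of the box and many hyperplanes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} The $d$ coordinate hyperplanes slice every edge of the cube $\{-1,1\}^d$. Can far fewer hyperplanes do the same? We show that at least $cd/\log d$ are needed, and at least $cnd/\log (nd)$ for the edges of the $n\times\ldots\times n$ box. The bound extends to algebraic hypersurfaces: if their degree is at most $a$, then $cd/(a^3\log d)$ of them are needed for the cube. The logarithm disappears for hyperplanes whose coefficients have boundedly many orders of magnitude.
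\end{abstract}

\maketitle

\section{Introduction and main result}\label{sec:introd}

A line slices at most two sides of a square, so it takes two lines to slice all four. How many hyperplanes are needed for the edges of a $d$-dimensional cube? We answer this question up to a single logarithmic factor.

Put $Q=Q^d=\{-1,1\}^d$ and $[d]=\{1,\ldots,d\}$. For $x\in Q$ and $j\in[d]$ let $x^j$ be the vertex obtained from $x$ by changing the sign of $x_j$. The segment $xx^j$ is an edge of {\sl direction} $j$. A real function $f$ {\sl slices} a segment $xy$ if $f(x)f(y)<0$, and a hyperplane slices it if the affine function defining the hyperplane does. Let $S(d)$ be the least number of hyperplanes that together slice all edges of $Q^d$. More generally, let $S^d(n)$ be the least number needed for the edges of all unit cells of the box $[0,n]^d$. Then $S^d(1)=S(d)$ and $S^d(n)\le nd$. Logarithms are to base 2, and the constants implied by $\ll$ and $\gg$ are absolute.

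B\'ar\'any and Frankl \cite{BarFra} proved that the largest number of cells of the box cut by one hyperplane is $V_dn^{d-1}(1+o(1))$, where $V_d$ is of order $\sqrt d$. A generic hyperplane slices as many edges as it cuts cells, up to $O_d(n^{d-2})$, so their theorem gives $S^d(n)\gg n\sqrt d$ when $d$ is fixed and $n$ is large. For the cube the corresponding count was made by O'Neil \cite{ONeil} in 1971, and it gives $S(d)\gg\sqrt d$. Counting cannot do better, while the long-standing conjecture is that $S(d)\gg d$, see the survey of Saks \cite{Saks}. The best upper bound is $\frac45d+O(1)$, by Soiffer et al.\ \cite{Soif}. Yehuda and Yehudayoff \cite{YY} raised the exponent in the lower bound to $0.57$, Klein \cite{Klein} to $\frac23$, and Sauermann and Xu \cite{SX1} to $\frac{13}{19}$, the last two up to logarithmic factors. The recent preprint \cite{Pre} gives $d^{1-o(1)}$. We prove

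\begin{theorem}\label{th:main} For all $d\ge2$ and $n\ge1$
\[
S(d)\gg\frac d{\log d}\quad\mbox{ and }\quad S^d(n)\gg\frac{nd}{\log (nd)}.
\]
\end{theorem}

This falls short of the conjecture by the factor $\log d$, which we have not been able to remove in general. The proof is sketched in Section~\ref{sec:outline}.

\smallskip
If the parity of $x$ is a function of the outputs of $m$ linear threshold gates, then $m$ hyperplanes slice all edges of $Q^d$. So in this case $m\gg d/\log d$, whatever the weights are. Paturi and Saks \cite{PS} obtained $d/\log^2d$ for threshold circuits of depth two with polynomially bounded weights.

The arguments in \cite{YY,Klein,SX1} rest on Bang's lemma from the plank problem. Ours is linear algebra, and it applies to polynomials of any degree. It also produces a vertex with few sliced edges.

\begin{theorem}\label{th:poly} Let $f_1,\ldots,f_m$ be real polynomials on $\R^d$ of degree at most $a$, where $a\ge1$. Assume $f_i$ involves at most $s_i\ge1$ of the variables. Then there is a vertex of $Q^d$ such that the number of edges at this vertex that are sliced by some $f_i$ is
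\[
\ll a^3\sum_{i=1}^m\log (2s_i).
\]
\end{theorem}

Thus $\gg d/(a^3\log d)$ hypersurfaces of degree at most $a$ are needed to slice all edges, and $\lceil d/a\rceil$ monomials suffice. For $a\ge2$ the only earlier lower bounds we know of come from counting. They give $d^{1/2-o(1)}$ for fixed $a$, by a theorem of Kane \cite{Kane}.

\medskip
For a large class of hyperplanes the conjecture holds as it stands. We say that an affine function $v_0+\sum_1^dv_jx_j$ has {\sl $r$ scales} if the nonzero numbers among $|v_1|,\ldots,|v_d|$ can be covered by $r$ intervals of the form $[\tau,2\tau]$ with $\tau>0$.

\begin{theorem}\label{th:scales} If $m$ hyperplanes, each having $r$ scales, slice the edges of all cells of $[0,n]^d$, then $m\ge nd/(5r)$.
\end{theorem}

For the cube and for integer coefficients $|v_j|\le C$, $j\in[d]$, this gives $d/(5\log (2C))$. The earlier bound in that case is $d/(4C)$, due to Sauermann and Xu \cite{SX2}.

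\bigskip
\section{Sign changes and the density of a subspace}\label{sec:density}

Let $H$ be the space of real functions on $Q$, with scalar product $\sum_{x\in Q}f(x)g(x)$ and norm $\|\cdot\|$. The monomials $\prod_{j\in A}x_j$, $A\subset[d]$, form an orthogonal basis of $H$. Write $W_k$ for the span of those with $|A|\le k$, and set
\[
w_k=\dim W_k=\binom d0+\ldots+\binom dk .
\]
A polynomial $f$ of degree at most $g$ defines an element of $W_g$, and $fW_k\subset W_{k+g}$.

The map $E_jf(x)=\frac12(f(x)-f(x^j))$ is the orthogonal projection to the span of the monomials containing $x_j$. This gives the familiar bound on the total influence (cf.\ \cite{NS}):
\begin{equation}\label{eq:degree}
\sum_{j=1}^d\|E_jf\|^2=\frac12\sum_{\mathrm{edges}\ xy}(f(x)-f(y))^2\le g\|f\|^2\quad\mbox{ for }f\in W_g.
\end{equation}
Let $b_P(x)$ denote the number of edges at $x$ that are sliced by the function $P$. On such an edge $(P(x)-P(y))^2\ge P(x)^2+P(y)^2$. Hence for $P\in W_g$
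\begin{equation}\label{eq:simple}
\sum_{x\in Q}P(x)^2b_P(x)\le2g\|P\|^2.
\end{equation}

We need a version of (\ref{eq:simple}) with a better behaved weight than $P^2$. The {\sl density} of a subspace $U\subset H$ is the function
\[
\rho_U(x)=\max\{u(x)^2: u\in U,\ \|u\|\le1\}.
\]
By the Cauchy--Schwarz inequality $\rho_U(x)=\sum_tu_t(x)^2$ for every orthonormal basis $u_1,u_2,\ldots$ of $U$. The two formulas show that
\begin{equation}\label{eq:rho}
\sum_{x\in Q}\rho_U(x)=\dim U,\quad\mbox{ and }\quad\rho_U\le\rho_{U'}\mbox{ whenever }U\subset U'.
\end{equation}
The notion is classical: $1/\rho_U$ is the Christoffel function of the theory of orthogonal polynomials. Multiplying $W_k$ by a fixed function and comparing dimensions is also a known device, see for instance Smolensky \cite{Smol}. Our main tool is the following estimate.

\begin{theorem}\label{th:sign} Assume $P\in W_g$ has no zero on $Q$. Let $h\ge1$, let $k$ be an integer with $0\le k\le\frac d2\left(1-\frac1h\right)$, and set $U=PW_k$. Then
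\[
\sum_{x\in Q}\rho_U(x)b_P(x)\le81h^2(g+h)\dim U.
\]
\end{theorem}

The proof is postponed to Section~\ref{sec:signproof}. The point is that the factor $81h^2(g+h)$ does not involve $k$, although the functions in $U$ may have degree $k+g$ and $k$ will be proportional to $d$.

\bigskip
\section{Outline of the proof}\label{sec:outline}

Suppose the affine functions $f_1,\ldots,f_m$ slice all edges, and let $P$ be their product. By (\ref{eq:simple}), $P$ changes sign on only $O(m)$ edges at a vertex chosen with weight $P^2$. This is no contradiction, since an edge may be sliced by two of the $f_i$. Leaving out one of the two factors would restore the sign change, but it would also alter the weight, and we have no control over the effect.

Densities give such control. As $PW_k\subset(P/f_i)W_{k+1}$, leaving out a factor and raising $k$ by one can only increase the density. When $k$ is proportional to $d$, the dimensions of the two spaces differ by a bounded factor. So after normalization every vertex keeps a fixed proportion of its weight.

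We therefore work with all products $P_\al=\prod f_i^{\al_i}$ at once. The exponents are random and independent, and the probability of $\al_i=t$ is proportional to $2^t$ for $0\le t\le\log(2d)$. Given $\al$, a vertex is chosen according to the density of $P_\al W_k$, for a suitable $k=k(\al)$. By Theorem~\ref{th:sign}, $P_\al$ slices $O(m\log d)$ edges at this vertex on average. If an edge is sliced by $f_i$ but not by $P_\al$, we lower $\al_i$ by one. The new product slices the edge and has at least comparable weight (Lemma~\ref{l:lower}), so there are few such edges as well. Lowering is impossible when $\al_i=0$, but this event is rare. Making it rare is the only purpose of the large exponents, and the only source of the logarithm.

\bigskip
\section{Preparations for the proof of Theorem~\ref{th:main}}\label{sec:prep}

First we reduce the box to the cube.

\begin{lemma}\label{l:box} Assume $m$ hyperplanes slice the edges of all cells of $[0,n]^d$. Then $m$ hyperplanes slice all edges of $Q^{nd}$. If the former have $r$ scales, then so do the latter.
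\end{lemma}

{\bf Proof.} Denote the coordinates of $\R^{nd}$ by $x_{jt}$, $j\in[d]$, $t\in[n]$. The affine map $\R^{nd}\to\R^d$ given by $y_j=\frac12\sum_t(1+x_{jt})$ takes every edge of $Q^{nd}$ onto an edge of a cell. Compose the $m$ affine functions with this map. The coefficient $v_j$ is replaced by $n$ coefficients equal to $v_j/2$, so the number of scales is preserved.\hfill\qed

\medskip
Next come two estimates on the growth of $w_k$.

\begin{lemma}\label{l:sum} If $h\ge1$ and $0\le k\le\frac d2\left(1-\frac1h\right)$, then $w_0+\ldots+w_k\le hw_k$.
\end{lemma}

{\bf Proof.} For $1\le i\le k$ we have $\binom d{i-1}=\frac i{d-i+1}\binom di\le\left(1-\frac1h\right)\binom di$. Summation gives $w_{t-1}\le\left(1-\frac1h\right)w_t$ for $1\le t\le k$, and the lemma follows by comparison with a geometric series.\hfill\qed

\begin{lemma}\label{l:ratio} If $a\ge1$ and $k$ are integers with $k-a+1\ge\frac d2\left(1-\frac1{2a}\right)$, then $w_{k+a}\le4w_k$.
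\end{lemma}

{\bf Proof.} For $t\ge k-a+1$ we have $\frac{d-t}{t+1}\le\frac{2a+1}{2a-1}$, and so $\binom d{t+1}\le\frac{2a+1}{2a-1}\binom dt$. The function $\log\frac{1+u}{1-u}$ is convex on $[0,\frac12]$ and vanishes at $0$, which shows that $\left(\frac{2a+1}{2a-1}\right)^a\le3$. Thus $\binom d{t+a}\le3\binom dt$. Adding these inequalities for $t=k-a+1,\ldots,k$ we get $w_{k+a}-w_k\le3w_k$.\hfill\qed

\bigskip
\section{Proof of Theorems~\ref{th:main} and \ref{th:poly}}\label{sec:proof}

We start with Theorem~\ref{th:poly}. Adding a small constant to each $f_i$ keeps all sliced edges sliced, so we can assume that no $f_i$ has a zero on $Q$. We also take $m\ge1$ and $a$ an integer. Set
\[
L_i=\lfloor\log (2s_i)\rfloor\ge1,\qquad L=L_1+\ldots+L_m.
\]
We want a vertex with $\ll a^3L$ sliced edges. If $d<16a^2L$, then any vertex will do. So we assume that
\begin{equation}\label{eq:small}
16a^2L\le d.
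\end{equation}

Let $\II$ be the set of integer vectors $\al=(\al_1,\ldots,\al_m)$ with $0\le\al_i\le L_i$, and let $e_1,\ldots,e_m$ be the standard basis of $\R^m$. For $\al\in\II$ define
\[
P_\al=\prod_{i=1}^mf_i^{\al_i},\qquad k(\al)=\left\lfloor\frac d2-\frac d{8a}\right\rfloor-a\sum_{i=1}^m\al_i,\qquad U_\al=P_\al W_{k(\al)}.
\]
By (\ref{eq:small})
\begin{equation}\label{eq:krange}
k(\al)-a+1>\frac d2-\frac d{8a}-aL-a\ge\frac d2\left(1-\frac1{2a}\right).
\end{equation}
In particular $k(\al)\ge0$. As $P_\al$ has no zero on $Q$, the dimension of $U_\al$ is $w_{k(\al)}$. Now put
\[
\pi(\al)=\prod_{i=1}^m\frac{2^{\al_i}}{2^{L_i+1}-1}\quad\mbox{ and }\quad\nu(\al,x)=\pi(\al)\,\frac{\rho_{U_\al}(x)}{w_{k(\al)}}.
\]
By (\ref{eq:rho}), $\nu$ is a probability measure on $\II\times Q$ whose marginal on $\II$ is $\pi$.

\begin{lemma}\label{l:lower} If $\al_i\ge1$, then $\nu(\al,x)\le8\nu(\al-e_i,x)$ for every $x\in Q$.
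\end{lemma}

{\bf Proof.} We have $k(\al-e_i)=k(\al)+a$ and $f_iW_{k(\al)}\subset W_{k(\al)+a}$. So $U_\al\subset U_{\al-e_i}$, and $\rho_{U_\al}\le\rho_{U_{\al-e_i}}$ by (\ref{eq:rho}). Lemma~\ref{l:ratio} and (\ref{eq:krange}) give $w_{k(\al-e_i)}\le4w_{k(\al)}$. Finally $\pi(\al)=2\pi(\al-e_i)$.\hfill\qed

\medskip
Consider the triples $(\al,x,j)\in\II\times Q\times[d]$ for which the edge $xx^j$ is sliced by some $f_i$, and let $i(x,j)$ be the smallest such $i$. Give the triple weight $\nu(\al,x)$. The total weight is the $\nu$-average of the number of sliced edges at $x$, so it is enough to show that the total weight is $\ll a^3L$. We split the triples into three classes:
\begin{itemize}
\item[$T_1$:] $P_\al$ slices $xx^j$;
\item[$T_2$:] $P_\al$ does not slice $xx^j$, and $\al_{i(x,j)}=0$;
\item[$T_3$:] $P_\al$ does not slice $xx^j$, and $\al_{i(x,j)}\ge1$.
\end{itemize}
Write $\omega_1,\omega_2,\omega_3$ for their weights.

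\smallskip
For $T_1$ we apply Theorem~\ref{th:sign} to each $P_\al$, with $g=aL$, $h=4a$ and $k=k(\al)$. This is allowed since $k(\al)\le\frac d2\left(1-\frac1{4a}\right)$. We get
\[
\omega_1\le\sum_{\al,x}\nu(\al,x)b_{P_\al}(x)\le81\cdot16a^2(aL+4a)\le6480\,a^3L.
\]

\smallskip
For $T_2$ observe that $f_i$ slices at most $s_i$ edges at any vertex. As $2^{L_i}>s_i$, the event $\al_i=0$ has probability $1/(2^{L_i+1}-1)\le1/s_i$. Therefore $\omega_2\le m\le L$.

\smallskip
Let now $(\al,x,j)\in T_3$ and $i=i(x,j)$. Then $P_\al(x)P_\al(x^j)>0$ and $f_i(x)f_i(x^j)<0$. So $P_{\al-e_i}$ slices $xx^j$, that is, $(\al-e_i,x,j)\in T_1$. The map $T_3\to T_1$ obtained this way is injective, because $i$ depends only on $x$ and $j$. By Lemma~\ref{l:lower}, $\omega_3\le8\omega_1$.

\smallskip
Altogether $\omega_1+\omega_2+\omega_3\le9\cdot6480\,a^3L+L$, which proves Theorem~\ref{th:poly}.\hfill\qed

\medskip
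For Theorem~\ref{th:main} take $a=1$ and $s_i=d$. When $m$ hyperplanes slice all edges, every vertex has $d$ sliced edges, so $d\ll m\log (2d)$. The bound on $S^d(n)$ follows from Lemma~\ref{l:box}.\hfill\qed

\bigskip
\section{Proof of Theorem~\ref{th:scales}}\label{sec:scales}

By Lemma~\ref{l:box} it suffices to show that $d\le5mr$ when $f_1,\ldots,f_m$ are affine functions with $r$ scales that slice all edges of $Q^d$. We use one factor for every scale, as in Newman's rational approximation of the sign function, which Paturi and Saks \cite{PS} applied to threshold circuits. Here the factors are vectors.

Let $[\tau_{it},2\tau_{it}]$, $t\in[r]$, be the intervals belonging to $f_i$, and define
\[
\Phi(x)=\bigotimes_{i\in[m],\,t\in[r]}\left(1,\ \frac{f_i(x)}{\tau_{it}}\right).
\]
This vector is never zero, and each of its coordinates is a polynomial of degree at most $mr$.

\begin{claim} $\langle\Phi(x),\Phi(y)\rangle\le\frac35|\Phi(x)||\Phi(y)|$ for every edge $xy$.
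\end{claim}

{\bf Proof.} The cosine of the angle between two tensor products is the product of the cosines for the factors. So it is enough to find one factor whose cosine is at most $\frac35$ in absolute value. Let $f_i$ slice the edge $xy$, of direction $j$, and choose $t$ so that the coefficient of $x_j$ in $f_i$ has absolute value in $[\tau_{it},2\tau_{it}]$. Put $u=f_i(x)/\tau_{it}$, $u'=f_i(y)/\tau_{it}$ and $D=|u-u'|$. Then $2\le D\le4$ and $-D^2/4\le uu'<0$. The angle $\phi$ between $(1,u)$ and $(1,u')$ satisfies
\[
|\cot\phi|=\frac{|1+uu'|}D\le\max\left\{\frac1D,\ \frac D4-\frac1D\right\}\le\frac34.
\]
Hence $|\cos\phi|\le\frac35$.\hfill\qed

\medskip
The claim implies $|\Phi(x)-\Phi(y)|^2\ge\frac25\left(|\Phi(x)|^2+|\Phi(y)|^2\right)$. Applying (\ref{eq:degree}) to each coordinate of $\Phi$ we get
\[
\frac d5\sum_{x\in Q}|\Phi(x)|^2\le\frac12\sum_{\mathrm{edges}\ xy}|\Phi(x)-\Phi(y)|^2\le mr\sum_{x\in Q}|\Phi(x)|^2,
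\]
and so $d\le5mr$.\hfill\qed

\bigskip
\section{Proof of Theorem~\ref{th:sign}}\label{sec:signproof}

Set $U_t=PW_t$ for $0\le t\le k$. By (\ref{eq:degree}) an orthonormal basis of $U_t$ has average total influence at most $t+g$. We will see that nearly $t$ of this is forced by dimensions alone, and that the sign changes of $P$ are controlled by what is left.

\smallskip
Write $\Pi_V$ for the orthogonal projection to a subspace $V\subset H$, and $V\ominus V'$ for the orthogonal complement of $V'\subset V$ in $V$. For a linear map $T:H\to H$ put $\|T\|_V^2=\sum_t\|Tu_t\|^2$, where $u_1,u_2,\ldots$ is an orthonormal basis of $V$. So $\|T\|_V$ is the Hilbert--Schmidt norm of $T\Pi_V$, and its square is additive over orthogonal direct sums of subspaces. Since $\|\Pi_V\|_{V'}^2$ is the trace of $\Pi_V\Pi_{V'}$,
\begin{equation}\label{eq:sym}
\|\Pi_V\|_{V'}=\|\Pi_{V'}\|_V,
\end{equation}
and consequently
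\begin{equation}\label{eq:equal}
\|I-\Pi_V\|_{V'}=\|I-\Pi_{V'}\|_V\quad\mbox{ if }\dim V=\dim V'.
\end{equation}
When $T$ is an orthogonal projection, the decomposition $T=T\Pi_{V'}+T(I-\Pi_{V'})$ and the triangle inequality give
\begin{equation}\label{eq:tri}
\|T\|_V\le\|T\|_{V'}+\|I-\Pi_{V'}\|_V.
\end{equation}

\medskip
We fix a direction $j$ and suppress it in the notation until the last step. Let $E=E_j$, let $Xf(x)=f(x^j)$, so that $X=I-2E$, and let $Z$ be multiplication by $x_j$. The maps $X$, $Z$ and $J=XZ$ are orthogonal, and $EZ=Z(I-E)$. Let $R$ be multiplication by the indicator function of the set of those $x$ for which $P$ slices $xx^j$. This is an orthogonal projection that commutes with $J$. Finally let $M$ be the space of the functions $Pf$ where $f\in H$ does not depend on $x_j$.

\begin{claim}\label{cl:edge} $JM$ is orthogonal to $M$, and $\|RF\|^2\le2\|EF\|^2$ for every $F\in M$.
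\end{claim}

{\bf Proof.} Consider an edge $xy$ of direction $j$ with $x_j=1$, and put $p=P(x)$, $q=P(y)$. On this edge a function $F\in M$ equals $\lambda(p,q)$ for some $\lambda\in\R$, and $JF$ equals $\lambda(-q,p)$. This proves the first statement. The contribution of the edge to $2\|EF\|^2$ is $\lambda^2(p-q)^2$. Its contribution to $\|RF\|^2$ is $\lambda^2(p^2+q^2)$ if $pq<0$, and zero otherwise. This proves the second.\hfill\qed

\medskip
Let $W'_t$ be the space of functions in $W_t$ that do not depend on $x_j$. Its dimension is $v_t=\binom{d-1}0+\ldots+\binom{d-1}t$, and $W_t=W'_t\oplus x_jW'_{t-1}$. Define
\[
A_t=PW'_t,\qquad B_t=A_t+ZA_t,\qquad G_t=A_t+JA_t.
\]
For $t=-1$ these spaces are $\{0\}$, and $v_{-1}=0$. Since $P$ has no zero, $\dim A_t=v_t$ and $\dim B_t=2v_t$. As $A_t\subset M$, Claim~\ref{cl:edge} shows that the sum defining $G_t$ is orthogonal, so $\dim G_t=2v_t$ as well. Also $U_t=A_t+ZA_{t-1}$, whence
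\[
B_{t-1}\subset U_t\subset B_t.
\]
From $ZB_t=B_t$ and $EZ=Z(I-E)$ we get $\|E\|_{B_t}=\|I-E\|_{B_t}$. The squares of these two numbers add up to $2v_t$, and so
\begin{equation}\label{eq:half}
\|E\|^2_{B_t}=v_t.
\end{equation}

Set $C_t=U_t\ominus B_{t-1}$, a space of dimension $v_t-v_{t-1}$, and
\begin{equation}\label{eq:delta}
\de_t=\|E\|_{C_t}^2=\|E\|^2_{U_t}-v_{t-1},\qquad\Delta_t=\de_0+\ldots+\de_t,
\end{equation}
with $\Delta_{-1}=0$. The second expression for $\de_t$ comes from (\ref{eq:half}).

\begin{claim}\label{cl:close} $\|I-\Pi_{G_t}\|^2_{B_t}\le8\Delta_t$ for $-1\le t\le k$.
\end{claim}

{\bf Proof.} The case $t=-1$ is trivial. For $t\ge0$ the spaces $C_0,\ldots,C_t$ are pairwise orthogonal subspaces of $B_t$. Let $C$ be their sum and $C'=B_t\ominus C$. Both have dimension $v_t$, and $\|E\|_C^2=\Delta_t$. By (\ref{eq:half}), $\|E\|^2_{C'}=v_t-\Delta_t$, that is, $\|I-E\|^2_{C'}=\Delta_t$.

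Write $\Pi=\Pi_{B_t}$. For $F\in B_t$ we have $(I-\Pi)F=0$, and therefore
\[
(I-\Pi)XF=-2(I-\Pi)EF=2(I-\Pi)(I-E)F.
\]
We use the first form on $C$ and the second on $C'$, and obtain $\|(I-\Pi)X\|^2_{B_t}\le8\Delta_t$. Both $A_t$ and $ZA_t$ lie in $B_t$, so
\[
\|I-\Pi\|^2_{G_t}=\|I-\Pi\|^2_{JA_t}=\|(I-\Pi)X\|^2_{ZA_t}\le8\Delta_t.
\]
Now (\ref{eq:equal}) gives the claim.\hfill\qed

\begin{claim}\label{cl:energy} $\|E\|^2_{A_k}\le9\Gamma$, where $\Gamma=\Delta_0+\ldots+\Delta_k$.
\end{claim}

{\bf Proof.} For $0\le t\le k$ let $Y=A_t\ominus A_{t-1}$. By Claim~\ref{cl:edge}, $Y$ is orthogonal to $JA_{t-1}$, hence to all of $G_{t-1}$. Further, $Y\subset U_t=B_{t-1}\oplus C_t$. So (\ref{eq:sym}) and Claim~\ref{cl:close} give
\[
\|I-\Pi_{C_t}\|_Y=\|\Pi_{B_{t-1}}\|_Y=\|\Pi_Y\|_{B_{t-1}}\le\|I-\Pi_{G_{t-1}}\|_{B_{t-1}}\le\sqrt{8\Delta_{t-1}}.
\]
By (\ref{eq:tri}) and the Cauchy--Schwarz inequality
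\[
\|E\|_Y\le\sqrt{\de_t}+\sqrt{8\Delta_{t-1}}\le3\sqrt{\Delta_t}.
\]
Squaring and adding for $t=0,\ldots,k$ proves the claim.\hfill\qed

\medskip
Since $R$ commutes with $J$, Claims~\ref{cl:edge} and \ref{cl:energy} show that
\[
\|R\|^2_{G_k}=2\|R\|^2_{A_k}\le4\|E\|^2_{A_k}\le36\Gamma.
\]
Then by (\ref{eq:tri}) and Claim~\ref{cl:close}
\begin{equation}\label{eq:onedir}
\|R\|_{U_k}\le\|R\|_{B_k}\le6\sqrt\Gamma+\sqrt{8\Delta_k}\le9\sqrt\Gamma.
\end{equation}

\medskip
It remains to sum over the directions. From here on we write $R_j$, $\de_{t,j}$, $\Delta_{t,j}$ and $\Gamma_j$. As $U_t\subset W_{t+g}$, inequality (\ref{eq:degree}) gives $\sum_j\|E_j\|^2_{U_t}\le(t+g)w_t$. On the other hand
\[
dv_{t-1}=\sum_{i=0}^ti\binom di=tw_t-(w_0+\ldots+w_{t-1}).
\]
The terms $tw_t$ cancel, and by (\ref{eq:delta}) and Lemma~\ref{l:sum}
\[
\sum_{j=1}^d\de_{t,j}\le gw_t+(w_0+\ldots+w_{t-1})\le(g+h)w_t.
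\]
Two more applications of Lemma~\ref{l:sum} give $\sum_j\Delta_{t,j}\le h(g+h)w_t$ and $\sum_j\Gamma_j\le h^2(g+h)w_k$. Recall that $U=U_k$ and that $\rho_U$ is the sum of the squares of an orthonormal basis of $U$. Thus by (\ref{eq:onedir})
\[
\sum_{x\in Q}\rho_U(x)b_P(x)=\sum_{j=1}^d\|R_j\|^2_{U}\le81h^2(g+h)w_k,
\]
and $w_k=\dim U$.\hfill\qed

\bigskip

\begin{thebibliography}{99}

\bibitem{BarFra}
B\'ar\'any, I., Frankl, P., Cells in the box and a hyperplane, arXiv:2004.12306 (2020).

\bibitem{Kane}
Kane, D. M., The correct exponent for the Gotsman--Linial conjecture, {\it Comput. Complexity}, \textbf{23} (2014), 151--175.

\bibitem{Klein}
Klein, O., Slicing all edges of an $n$-cube requires $n^{2/3}$ hyperplanes, {\it Proc. 64th IEEE Symposium on Foundations of Computer Science} (2023).

\bibitem{NS}
Nisan, N., Szegedy, M., On the degree of Boolean functions as real polynomials, {\it Comput. Complexity}, \textbf{4} (1994), 301--313.

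\bibitem{ONeil}
O'Neil, P. E., Hyperplane cuts of an $n$-cube, {\it Discrete Math.}, \textbf{1} (1971), 193--195.

\bibitem{PS}
Paturi, R., Saks, M. E., Approximating threshold circuits by rational functions, {\it Inform. and Comput.}, \textbf{112} (1994), 257--272.

\bibitem{Saks}
Saks, M. E., Slicing the hypercube, in {\it Surveys in Combinatorics 1993}, London Math. Soc. Lecture Note Ser. 187, Cambridge University Press, 1993, 211--255.

\bibitem{SX1}
Sauermann, L., Xu, Z., Improved lower bound for hypercube edge slicing, preprint (2025).

\bibitem{SX2}
Sauermann, L., Xu, Z., Nondegenerate hyperplane covers, preprint.

\bibitem{Pre}
Slicing the hypercube requires $n^{1-o(1)}$ hyperplanes, arXiv:2612.14138 (2026).

\bibitem{Smol}
Smolensky, R., Algebraic methods in the theory of lower bounds for Boolean circuit complexity, {\it Proc. 19th ACM Symposium on Theory of Computing} (1987), 77--82.

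\bibitem{Soif}
Soiffer, D., Itty, N., Rosin, C. D., Bruell, B., DiCicco, M., S\'ark\"ozy, G. N., Offstein, R., Reichman, D., Improved upper bounds for slicing the hypercube, arXiv:2602.16807 (2026).

\bibitem{YY}
Yehuda, G., Yehudayoff, A., Slicing the hypercube is not easy, arXiv:2102.05536 (2021).

\end{thebibliography}
\end{document}
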